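\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fractional Laplacians on semialgebraic regions]
{Exact eigenvalue asymptotics of fractional Laplacians on semialgebraic regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

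\begin{abstract}
We study the Dirichlet fractional Laplacian of order $\alpha\in(0,2]$ on an
arbitrary semialgebraic open subset of $\R^d$, possibly of infinite volume,
with a potential that is a power of the modulus of a polynomial. Whenever the
spectrum is discrete, we prove that the counting function is asymptotic to
$c\lambda^{\gamma/\alpha}(\log\lambda)^k$. The exponents are determined by the
volume of an explicit set, and the constant is an average of Weyl terms of
cylinders. No homogeneity, boundary regularity or splitting of variables is
assumed. Without a potential, the operator has the same leading asymptotics as
the corresponding power of the Dirichlet Laplacian only when $\gamma=d$ or
$\alpha=2$.
\end{abstract}

\maketitle

\section{Background and main results}

Weyl's law expresses the number of eigenvalues of an elliptic operator through a
volume in phase space. It says nothing when this volume is infinite, although
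the spectrum may still be discrete. For the Laplacian this situation has been
studied since the 1970s, one class of examples at a time. For non-local
operators, even the basic examples appear to be open.

\smallskip

Let $d\ge1$ and $\alpha\in(0,2]$. The operator $(-\Delta)^{\alpha/2}$ has the
quadratic form
\[
\E(u)=\int_{\R^d}|\xi|^\alpha|\widehat u(\xi)|^2\,d\xi,\qquad u\in H^{\alpha/2}(\R^d),
\]
and its heat kernel $p(t,x,y)$ is the transition density of the isotropic
$\alpha$-stable process. For an open set $D$, let $\F_D$ be the closure of
$C_c^\infty(D)$ in $H^{\alpha/2}(\R^d)$. The restriction of $\E$ to $\F_D$
defines the Dirichlet fractional Laplacian $(-\Delta)^{\alpha/2}|_D$. If $D$ has
finite volume, the number $N(\lambda)$ of its eigenvalues in $[0,\lambda]$
satisfies
\begin{equation}\label{e:weyl}
N(\lambda)\sim(2\pi)^{-d}|B(0,1)|\,|D|\,\lambda^{d/\alpha},\qquad\lambda\to\infty;
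\end{equation}
see Blumenthal and Getoor \cite{BG}, and \cite[Theorem 3.1]{Fr}.

\smallskip

Two results of Simon \cite{Si}, for $d=\alpha=2$, show what can happen when the
volume in phase space is infinite.
\begin{itemize}
\item[(i)] For the Dirichlet Laplacian on $\{|x_1||x_2|^a<1\}$, one has
$N(\lambda)\sim c_a\lambda^{(1+a)/2}$ if $a>1$, and
$N(\lambda)\sim\pi^{-1}\lambda\log\lambda$ if $a=1$.
\item[(ii)] For $-\Delta+x_1^2x_2^2$ on $\R^2$, one has
$N(\lambda)\sim\pi^{-1}\lambda^{3/2}\log\lambda$.
\end{itemize}
Horn-shaped regions were treated by Rozenblum \cite{Ro} and van den Berg
\cite{vdB1,vdB2}, potentials vanishing along a cone by Robert \cite{Rob} and
Solomyak \cite{So}, and products of powers of the coordinates by Camus and
Rautenberg \cite{CR}. See \cite{Le} for a survey and \cite{GW} for uniform
bounds. In these works, the directions along which the region or the valley of
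the potential goes to infinity are part of the hypotheses. For a general
non-negative polynomial potential, Fefferman and Phong determined $N(\lambda)$
up to constants by counting cubes; see \cite{Fe}. Boyarchenko and Levendorski\u{\i}
\cite{BL} conjectured exact formulas for quasi-homogeneous polynomial electric
and magnetic fields, in terms of a limit of rescaled measures on coadjoint
orbits, and they proved these formulas in many cases.

All of these results concern differential operators. For $\alpha<2$, different
parts of the region interact through jumps, and the operator is not the sum of a
longitudinal and a transversal part. Expanding cylinders were studied in
\cite{AFM}, but we know of no exact asymptotics of $N(\lambda)$ on a set of
infinite volume.

\medskip

\noindent{\bf Notation.}
We write $f\sim g$ if $f/g\to1$, and $f\simeq g$ if $f/g$ stays between two
positive constants. The Lebesgue measure of $A$ is $|A|$, and
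$\delta_A(x):=\dist(x,A^c)\in[0,\infty]$. For a non-negative self-adjoint
operator $L$, $N(\lambda;L)$ is the dimension of its spectral subspace for
$[0,\lambda]$. Functions on an open set are extended by zero. The numbering of
the constants $c_1,c_2,\dots$ restarts in each statement. We set
$\sup\emptyset=0$.

\subsection{Setting and main result}

A subset of $\R^d$ is \emph{semialgebraic} if it is a finite Boolean combination
of sets $\{f>0\}$, with $f$ a real polynomial. We fix a non-empty open
semialgebraic set $D\subset\R^d$, a real polynomial $P$ and a number $\kappa>0$,
and we consider
\[
H:=(-\Delta)^{\alpha/2}|_D+V,\qquad V:=|P|^\kappa .
\]
The choices $P=0$ and $D=\R^d$ are allowed, and $\kappa=1$ gives every
non-negative polynomial potential. We write $N(\lambda):=N(\lambda;H)$,
$Z(t):=\Tr e^{-tH}$ and $\beta:=\alpha/\kappa$.

The answer depends on how $D$ and $V$ look under magnification. Fix an integer
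$m\ge0$ with $m\ge\deg P$.

\begin{definition}
(1) A \emph{pair} $\sigma=(\Omega,q)$ consists of a non-empty open set
$\Omega\subset\R^d$ and a real polynomial $q$ of degree at most $m$. The set of
pairs is denoted by $\Y$. We write $\Omega_n\to\Omega$ if
$\delta_{\Omega_n}\to\delta_\Omega$ pointwise, and $(\Omega_n,q_n)\to(\Omega,q)$
if in addition $q_n\to q$.

\noindent(2) For $x\in\R^d$ and $r>0$, the \emph{magnification} of
$\sigma=(\Omega,q)$ at $x$ and scale $r$ is
\[
T_{x,r}\sigma:=\big(r^{-1}(\Omega-x),\ r^\beta q(x+r\,\cdot)\big).
\]

\noindent(3) The \emph{local radius} of $\sigma$ at $x$ is
\[
\rho_\sigma(x):=\sup\big\{r>0:\ B(x,r)\subset\Omega\text{ and }
|q|^\kappa\le r^{-\alpha}\text{ on }B(x,r)\big\}.
\]
\end{definition}

Let $H_\sigma:=(-\Delta)^{\alpha/2}|_\Omega+|q|^\kappa$, and let
$p_\sigma(t,x,y)$ be its heat kernel. Our data form the pair $\sigma_0:=(D,P)$.
Put $\rho:=\rho_{\sigma_0}$ and
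\[
v(r):=|\{x\in\R^d:\rho(x)>r\}|.
\]
If $V=0$, then $\rho=\delta_D$ and $v(r)$ is the volume of an inner parallel set
of $D$. When $0<v(r)<\infty$, we define a measure $\mu_r$ on $\Y$ by
\begin{equation}\label{e:mur}
\int\phi\,d\mu_r:=\frac1{v(r)}\int_{\R^d}\phi(T_{x,r}\sigma_0)\,dx .
\end{equation}

Suppose that $\sigma=(\Omega,q)$ is a pair with $\Omega$ semialgebraic. Then
$E_\sigma:=\{y:T_{y,1}\sigma=\sigma\}$ is a closed subgroup of $\R^d$ with
finitely many components, so it is a linear subspace. Thus $\Omega$ is the
cylinder $E_\sigma+\omega$ over $\omega:=\Omega\cap E_\sigma^\perp$. The Fourier
transform along $E_\sigma$ decomposes $H_\sigma$ into the operators
\[
H_\sigma(\xi):=(|\xi|^2-\Delta)^{\alpha/2}|_\omega+|q|^\kappa
\quad\text{on }L^2(\omega),\qquad\xi\in E_\sigma,
\]
with zero exterior condition. If $E_\sigma=\R^d$, then $H_\sigma(\xi)$ is the
number $|\xi|^\alpha+|q|^\kappa$. Lebesgue measure on $\{0\}$ is the unit mass.

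\begin{theorem}\label{Main}
Let $d\ge1$ and $\alpha\in(0,2]$, and let $D$ and $V$ be as above.

\smallskip\noindent{\rm(1)}
The spectrum of $H$ is discrete if and only if $v(r)<\infty$ for all $r>0$, and
this holds if and only if $\rho(x)\to0$ as $|x|\to\infty$.

\smallskip\noindent{\rm(2)}
Suppose that the spectrum is discrete. Then there are $c_0>0$, $\gamma\ge d$ and
an integer $k\ge0$ such that
\begin{equation}\label{e:v}
v(r)\sim c_0\,r^{d-\gamma}\log^k(1/r),\qquad r\to0 .
\end{equation}
As $r\to0$, the measures $\mu_r$ converge vaguely to a Radon measure $\mu$ on
$\Y$, and
\[
A:=\int p_\sigma(1,0,0)\,\mu(d\sigma)\in(0,\infty).
\]
With $C_\alpha:=A/\Gamma(1+\gamma/\alpha)$, we have
\begin{equation}\label{e:main}
Z(t)\sim A\,t^{-d/\alpha}v(t^{1/\alpha})\quad(t\to0),\qquad
N(\lambda)\sim C_\alpha\,\lambda^{d/\alpha}v(\lambda^{-1/\alpha})\quad(\lambda\to\infty).
\end{equation}
The constant has the following description.
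\begin{itemize}
\item[(i)] If $\gamma=d$, then $C_\alpha=(2\pi)^{-d}|B(0,1)|$.
\item[(ii)] In general, there is a measure $\nu$ on pairs with semialgebraic
$\Omega$ such that
\begin{equation}\label{e:nu}
\int f\,d\mu=\int\!\int_{E_\sigma^\perp}f(T_{y,1}\sigma)\,dy\,\nu(d\sigma)
\qquad\text{for all Borel }f\ge0 .
\end{equation}
For $\nu$-a.e.\ $\sigma$, every $H_\sigma(\xi)$ has discrete spectrum, and
\begin{equation}\label{e:cyl}
C_\alpha=\int\!\int_{E_\sigma}N\big(1;H_\sigma(\xi)\big)\,
\frac{d\xi}{(2\pi)^{\dim E_\sigma}}\,\nu(d\sigma).
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
(i) By \eqref{e:v} and \eqref{e:main},
$N(\lambda)\sim c_0\alpha^{-k}C_\alpha\lambda^{\gamma/\alpha}\log^k\lambda$. To
our knowledge, the existence of such asymptotics for every semialgebraic region,
or for every non-negative polynomial potential, is new also for $\alpha=2$.

\noindent(ii) If $V=0$, then $v$, $\gamma$, $k$ and $\mu$ depend only on $D$, and
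$\gamma$ is rational. One measure therefore gives the constants for all
$\alpha$.

\noindent(iii) Part (2)(i) says that \eqref{e:weyl} remains true, with $|D|$
replaced by $v(\lambda^{-1/\alpha})$, as long as $v$ diverges at most
logarithmically.
\end{remark}

The proof starts from the observation that the normalized heat trace is the
integral against $\mu_r$ of one fixed function on $\Y$. There are three steps in
passing to the limit.
(1) The heat kernel is not continuous on $\Y$, as finely perforated sets show. We
prove that it is continuous along a semialgebraic family. This is a result in the
spirit of \v{S}ver\'ak's theorem \cite{Sv} on planar sets with a bounded number of
holes, and we follow the variational scheme of Mosco \cite{Mo}.
(2) We prove that $\mu_r$ converges, by testing it against semialgebraic functions
and applying the theorem of Comte, Lion and Rolin \cite{CLR} on volumes. No
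description of the ends of $D$ is needed.
(3) We show that the places where $\rho$ is much smaller than $t^{1/\alpha}$ carry
a small fraction of $Z(t)$.
The idea of describing the leading term by a limit of rescaled measures appears in
\cite{BL}. Our $\mu$ is also an infinite-mass analogue of the local limits of
\cite{BS}.

\subsection{Relation with powers of the Dirichlet Laplacian}

Let $V=0$, and denote the eigenvalues of $(-\Delta)^{\alpha/2}|_D$ by
$\lambda_n(\alpha)$. Chen and Song \cite{CS} showed that
$\lambda_n(\alpha)\le\lambda_n(2)^{\alpha/2}$ on bounded domains. For sets of
finite volume, the two sides are asymptotically equal by \eqref{e:weyl}. The next
result determines when this equality persists.

\begin{proposition}\label{p:power}
Suppose that $V=0$ and $\delta_D(x)\to0$ as $|x|\to\infty$. For
$0<\alpha_1<\alpha_2\le2$,
\[
\lim_{n\to\infty}\frac{\lambda_n(\alpha_1)^{1/\alpha_1}}{\lambda_n(\alpha_2)^{1/\alpha_2}}
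=\Big(\frac{C_{\alpha_2}}{C_{\alpha_1}}\Big)^{1/\gamma}.
\]
The limit equals $1$ if $\gamma=d$, and is strictly less than $1$ if $\gamma>d$.
\end{proposition}

\begin{proof}
The function $s\mapsto s^dv(1/s)$ is regularly varying of index $\gamma$, so the
limit follows from \eqref{e:main}. For $\gamma=d$ we use Theorem
\ref{Main}(2)(i).

Let $\gamma>d$, and regard $\mu$ as a measure on open sets. By Lemmas
\ref{l:limit} and \ref{l:inv} below, $\mu$ is translation invariant and carried
by semialgebraic sets, and for all $s,R>0$,
\[
s^{d-\gamma}=\int\frac{|\{y\in B(0,R):\delta_\Omega(y)>s\}|}{|B(0,R)|}\,\mu(d\Omega).
\]
If $\Omega$ is semialgebraic and $|\Omega^c|=0$, the integrand tends to $1$ as
$R\to\infty$, by Lemma \ref{l:tube}. Using Fatou's lemma and then letting
$s\to\infty$, we see that $|\Omega^c|>0$ for $\mu$-a.e.\ $\Omega$.

Put $\tau=\alpha_1/\alpha_2$ and $L_i=(-\Delta)^{\alpha_i/2}|_\Omega$. Let
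$p^{(i)}_\Omega$ and $\widetilde p_\Omega$ be the heat kernels of $L_i$ and
$L_2^\tau$. If $Y$ is the $\alpha_2$-stable process and $S$ is an independent
$\tau$-stable subordinator, then $Y_{S_t}$ is $\alpha_1$-stable. It stays in
$\Omega$ up to time $t$ whenever $Y$ does so up to time $S_t$. Hence
$\widetilde p_\Omega\le p^{(1)}_\Omega$. By \eqref{e:At} and the identity
$\mathbb E[S_1^{-a}]=\Gamma(1+a/\tau)/\Gamma(1+a)$,
\[
\int\widetilde p_\Omega(1,0,0)\,\mu(d\Omega)
=\mathbb E\int p^{(2)}_\Omega(S_1,0,0)\,\mu(d\Omega)
=\Gamma(1+\gamma/\alpha_1)\,C_{\alpha_2}.
\]
Thus $C_{\alpha_2}\le C_{\alpha_1}$.

Suppose that equality holds. By translation invariance, for $\mu$-a.e.\ $\Omega$
we have $\widetilde p_\Omega(1,y,y)=p_\Omega^{(1)}(1,y,y)$ for a.e.\ $y$. The
semigroup property and the inequality between the kernels then force the kernels
to agree a.e.\ at time $1/2$, so $L_1=L_2^\tau$. However, for
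$0\le u\in C_c^\infty(\Omega)$ with $u\neq0$,
\[
\langle u,L_2^\tau u\rangle-\langle u,L_1u\rangle
=\frac{\tau}{\Gamma(1-\tau)}\int_0^\infty\!\!\iint
\big(p^{(2)}_{\R^d}-p^{(2)}_\Omega\big)(s,x,y)\,u(x)u(y)\,dx\,dy\,\frac{ds}{s^{1+\tau}} .
\]
The difference of the kernels is at least
$\int_{\Omega^c}p^{(2)}_{\R^d}(s/2,x,z)p^{(2)}_{\R^d}(s/2,z,y)\,dz$, which is
positive when $|\Omega^c|>0$. This is a contradiction.
\end{proof}

\subsection{A basic example}

For a horn, the constant involves the whole family of relativistic operators on
the cross-section.

\begin{example}\label{ex:horn}
Let $d\ge2$, let $\omega\subset\R^{d-1}$ be non-empty, bounded, open and
semialgebraic, and let $b\in(0,1/(d-1))$ be rational. Take $V=0$ and
\[
D=\{(x_1,\tilde x):\ x_1>1,\ x_1^{\,b}\,\tilde x\in\omega\}.
\]
Let $\Lambda_j(\xi)$, $j\ge1$, be the eigenvalues of
$(\xi^2-\Delta)^{\alpha/2}|_\omega$. Then $\gamma=1+1/b$ and
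\[
N(\lambda)\sim\frac{\lambda^{\gamma/\alpha}}{\pi(1+b)}
\sum_{j\ge1}\int_0^\infty\Lambda_j(\xi)^{-\gamma/\alpha}\,d\xi .
\]
\end{example}

\begin{proof}
Write $x=(r^{-1/b}s,rz)$ with $s>0$. For $y$ in a bounded set and small $r$, we
have $y\in r^{-1}(D-x)$ if and only if
$(s+r^{1+1/b}y_1)^b(z+\tilde y)\in\omega$. Hence $r^{-1}(D-x)$ converges to
$\Omega_{s,z}:=\R\times(s^{-b}\omega-z)$.

Let $\phi\in C_c(\Y)$, and suppose that $\phi(T_{x,r}\sigma_0)\ne0$. Then $D$
contains a ball of radius $c_1r$ within distance $c_2r$ of $x$. So either $x$ lies
in a fixed bounded set, or $0<s\le c_3$ and $|z|\le c_3s^{-b}$. The latter region
has finite measure, because $b(d-1)<1$. Dominated convergence gives
\[
\lim_{r\to0}r^{1+1/b-d}\int\phi(T_{x,r}\sigma_0)\,dx
=\int_0^\infty\!\!\int_{\R^{d-1}}\phi(\Omega_{s,z},0)\,dz\,ds .
\]
Therefore $\gamma=1+1/b$, $k=0$, and the right-hand side is $c_0\int\phi\,d\mu$.
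By \eqref{e:plan} and scaling,
\[
c_0A=\frac1\pi\sum_j\int_0^\infty\!\!\int_0^\infty s^be^{-s^{b\alpha}\Lambda_j(\xi)}\,ds\,d\xi
=\frac{\Gamma(1+\gamma/\alpha)}{\pi(1+b)}\sum_j\int_0^\infty\Lambda_j(\xi)^{-\gamma/\alpha}\,d\xi .
\]
Now apply \eqref{e:main}.
\end{proof}

For $\alpha=2$ one has $\Lambda_j(\xi)=\xi^2+\Lambda_j(0)$, and the sum reduces to
the spectral zeta function of $\omega$, as in the classical formulas.

\medskip

Section 2 recalls the facts from real algebraic geometry that we need, and finds
the order of $N(\lambda)$. Sections 3, 4 and 5 carry out the three steps above.
Section 6 completes the proof of Theorem \ref{Main} and gives two examples with
logarithms.

\section{Preparations}

\subsection{Preliminary facts}

A \emph{semialgebraic family} is the family of fibres $A_a=\{x:(a,x)\in A\}$ of a
semialgebraic set $A\subset\R^l\times\R^n$. A function is semialgebraic if its
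graph is. We use the following standard facts; see \cite{BCR,vdD}.
\begin{itemize}
\item Sets defined from semialgebraic sets by first-order formulas are
semialgebraic.
\item A semialgebraic set is a finite union of connected smooth submanifolds, and
its boundary in $\R^n$ has dimension less than $n$.
\item A semialgebraic equivalence relation has a semialgebraic set of
representatives \cite[Chapter 6, (1.2)]{vdD}.
\end{itemize}

\begin{lemma}\label{l:tube}
For every semialgebraic family $\{A_a\}$ in $\R^n$, there is $c_1>0$ such that for
all $a$, $z\in\R^n$ and $0<\eta\le r$,
\[
|\{x\in B(z,r):\dist(x,\partial A_a)\le\eta\}|\le c_1\eta r^{n-1}.
\]
\end{lemma}

\begin{proof}
Multiply together those polynomials in a description of $A_a$ that do not vanish
identically in $x$. The product is a non-zero polynomial of bounded degree, and it
vanishes on $\partial A_a$. For the zero set of such a polynomial, the estimate is
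Wongkew's theorem \cite{Wo}, with a constant that depends only on $n$ and the
degree.
\end{proof}

\begin{lemma}\label{l:vol}
Let $\{A_{r,s}\}_{r,s>0}$ be a semialgebraic family in $\R^n$, and suppose that
$w(r):=|A_{r,r^\beta}|$ is finite for small $r$. Then either $w(r)=0$ for all small
$r$, or $w(r)\sim cr^a\log^j(1/r)$ as $r\to0$, with $c>0$, $a\in\Q(\beta)$ and an
integer $j\ge0$. If the family does not depend on $s$, then $a\in\Q$.
\end{lemma}

\begin{proof}
By \cite{CLR}, the set of $(r,s)$ with $|A_{r,s}|<\infty$ is globally subanalytic.
On this set, $|A_{r,s}|$ is a polynomial in finitely many positive globally
subanalytic functions $f_i(r,s)$ and their logarithms.

Call a function definable if it is definable in the real field expanded by the
restricted analytic functions and the powers with exponents in $\Q(\beta)$. By
\cite{Mi}, a definable function of $r$ either vanishes for small $r$, or is
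asymptotic to $cr^a$ with $c\ne0$ and $a\in\Q(\beta)$. Hence
$f_i(r,r^\beta)=r^{a_i}u_i(r)$, where $u_i$ is definable and has a positive limit.
Then $\log u_i$ is definable for small $r$. It follows that $w(r)$ is a finite sum
$\sum_jb_j(r)\log^j(1/r)$ with definable $b_j$. The terms that do not vanish
eventually have pairwise different orders of growth, so one of them dominates. For
the last assertion, run the same argument with $\beta$ replaced by $1$.
\end{proof}

The next result is due to Br\"ocker \cite{Br}; see also \cite{LS}.

\begin{lemma}\label{l:haus}
Consider a semialgebraic family of non-empty compact subsets of a fixed ball. The
Hausdorff limit of any convergent sequence of its members is semialgebraic.
\end{lemma}

We turn to pairs. Convergence $\Omega_n\to\Omega$ is the same as Hausdorff
convergence of $\Omega_n^c\cup\{\infty\}$ in the one-point compactification of
$\R^d$. So the open subsets of $\R^d$, including $\emptyset$, form a compact
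metrizable space, and $\Y$ is locally compact and second countable. The maps
$T_{x,r}$ are homeomorphisms of $\Y$, and
\begin{equation}\label{e:scale}
\begin{gathered}
T_{y,s}T_{x,r}=T_{x+ry,rs},\qquad
\rho_{T_{x,r}\sigma}(y)=r^{-1}\rho_\sigma(x+ry),\\
p_{T_{x,r}\sigma}(t,y,y)=r^dp_\sigma(r^\alpha t,x+ry,x+ry).
\end{gathered}
\end{equation}

For $q\ne0$, $\rho_\sigma(x)$ is the minimum of $\delta_\Omega(x)$ and the unique
$r$ with $r^\alpha\sup_{B(x,r)}|q|^\kappa=1$. For $q=0$ it is $\delta_\Omega(x)$.
Hence $(\sigma,x)\mapsto\rho_\sigma(x)\in[0,\infty]$ is continuous, and it is
positive exactly for $x\in\Omega$. If $\sigma\ne(\R^d,0)$, then $\rho_\sigma$ is
finite and $1$-Lipschitz. The sets
\[
\Y_{R,\eta}:=\Big\{\sigma\in\Y:\ \max_{|y|\le R}\rho_\sigma(y)\ge\eta\Big\},\qquad R,\eta>0,
\]
are compact, since a bound for $q$ on a ball of radius $\eta$ inside $B(0,R+\eta)$
bounds its coefficients. Every compact subset of $\Y$ lies in one of them.

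Finally, we recall some facts on Dirichlet forms \cite[Sections 4.4 and 6.1]{FOT}.
The space $\F_\Omega$ consists of those $u\in H^{\alpha/2}(\R^d)$ whose
quasi-continuous version vanishes quasi-everywhere (q.e.) on $\Omega^c$. The form
domain of $H_\sigma$ is $\F_\Omega\cap L^2(|q|^\kappa dx)$, and $C_c^\infty(\Omega)$
is a form core. The kernel $p_\sigma$, given by the Feynman--Kac formula, is
symmetric and continuous on $\Omega\times\Omega$, and $0\le p_\sigma\le p$. A smooth
submanifold of dimension at most $d-\alpha$ has zero capacity
\cite[Theorem 5.1.9]{AH}.

\subsection{Order of the counting function}

We use a counting of cubes in the manner of \cite{Fe}.

\begin{lemma}\label{l:low}{\bf(Lower bound)}
There are $c_1,c_2>0$ such that $N(c_1r^{-\alpha})\ge c_2r^{-d}v(r)$ for all $r>0$.
\end{lemma}

\begin{proof}
A maximal $2r$-separated subset $\{x_i\}$ of $\{\rho>r\}$ has at least
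$v(r)/|B(0,2r)|$ points. Fix a non-zero $\psi\in C_c^\infty(B(0,1))$. The functions
$\psi((\cdot-x_i)/r)$ have disjoint supports in $D$, on which $V\le r^{-\alpha}$.
For $u$ in their span, H\"older's inequality gives
$\E(u)\le\|\nabla u\|_2^\alpha\|u\|_2^{2-\alpha}\le c_3r^{-\alpha}\|u\|_2^2$. The
min-max principle finishes the proof.
\end{proof}

For $r>0$, let $G_r:=\{x\in D:V(x)<r^{-\alpha}\}$, and divide $\R^d$ into a grid of
cubes of side $r$. Call such a cube $Q$ \emph{wide} if $|Q\cap G_r|>|Q|/2$, and
\emph{narrow} otherwise. Let $u_Q$ be the mean of $u$ over $Q$.

\begin{lemma}\label{l:cube}
There are $\theta\in(0,1/2)$ and $c_1>0$ such that the following hold for all
$r>0$.
\begin{itemize}
\item[(i)] If $Q$ is wide, then $|Q\cap\{\rho>\theta r\}|\ge|Q|/4$.
\item[(ii)] For every $u$ in the form domain of $H$,
\[
\sum_{Q\ {\rm narrow}}\int_Qu^2\,dx+\sum_{Q\ {\rm wide}}\int_Q(u-u_Q)^2\,dx
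\le c_1r^\alpha\Big(\E(u)+\int Vu^2\,dx\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sets $G_r$ belong to the semialgebraic family $\{x\in D:|P(x)|<s\}$, $s>0$.
By Lemma \ref{l:tube}, we can choose $\theta$ so that at most a quarter of any cube
$Q$ of side $r$ lies within distance $2\theta r$ of $\partial G_r$. At the other
points $x$ of $Q\cap G_r$ we have $B(x,2\theta r)\subset G_r$, and so
$\rho(x)\ge2\theta r$.

(ii) Let $t=r^\alpha$. Since $t|\xi|^\alpha\ge1-e^{-t|\xi|^\alpha}$, and
$p(t,x,y)\ge c_2r^{-d}$ when $x$ and $y$ lie in the same cube,
\[
r^\alpha\E(u)\ge\frac12\iint(u(x)-u(y))^2p(t,x,y)\,dx\,dy
\ge c_2\sum_Q\int_Q(u-u_Q)^2\,dx .
\]
Outside $G_r$ we have $u^2\le r^\alpha Vu^2$ a.e., because $u=0$ a.e.\ outside $D$.
For a narrow cube this gives
\[
\frac{|Q|}2u_Q^2\le\int_{Q\setminus G_r}u_Q^2\,dx
\le2\int_Q(u-u_Q)^2\,dx+2r^\alpha\int_QVu^2\,dx .
\]
The two estimates together prove (ii).
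\end{proof}

\begin{lemma}\label{l:up}{\bf(Upper bound)}
There is $c_1>0$ such that $N(c_1r^{-\alpha})\le4r^{-d}v(\theta r)$ for all $r>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:cube}(i), there are at most $4r^{-d}v(\theta r)$ wide cubes. If $u$
has mean zero on each of them, Lemma \ref{l:cube}(ii) shows that the form of $H$ at
$u$ is at least $c_2r^{-\alpha}\|u\|_2^2$. Take $c_1=c_2/2$ and use the min-max
principle.
\end{proof}

\begin{proposition}\label{p:order}
Theorem $\ref{Main}(1)$ holds. If the spectrum is discrete, then \eqref{e:v} holds
with $\gamma\ge d$, and
\begin{equation}\label{e:order}
Z(r^\alpha)\simeq r^{-d}v(r)\qquad\text{for small }r>0.
\end{equation}
\end{proposition}

\begin{proof}
By Lemmas \ref{l:low} and \ref{l:up}, $N$ is finite everywhere if and only if $v$
is. Since $\rho$ is either $1$-Lipschitz or identically infinite, this is equivalent
to $\rho(x)\to0$ as $|x|\to\infty$.

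Next, $\rho(x)>r$ if and only if the closed ball $\overline B(x,r)$ lies in $D$ and
$r^\beta|P|<1$ on it. So Lemma \ref{l:vol} applies to $v$. As $v$ is non-increasing
and positive for small $r$, we obtain \eqref{e:v} with $\gamma\ge d$, and
$\gamma\in\Q$ if $P=0$. The two bounds now read
$N(\lambda)\simeq\lambda^{\gamma/\alpha}\log^k\lambda$ for large $\lambda$. Inserting
this into $Z(t)=t\int_0^\infty e^{-t\lambda}N(\lambda)\,d\lambda$ gives
\eqref{e:order}.
\end{proof}

\emph{In Sections $3$--$5$ we assume that the spectrum of $H$ is discrete.} We denote
by $\X$ the closure in $\Y$ of the set $\{T_{x,r}\sigma_0:x\in\R^d,\ r>0\}$.

\section{Step I: continuity of the heat kernel}

In this section, $\sigma_n=(\Omega_n,q_n)=T_{x_n,r_n}\sigma_0$ is a sequence that
converges to some $\sigma=(\Omega,q)\in\X$. Put $K_n=\Omega_n^c$ and $K=\Omega^c$.
The sets $K_n$ belong to one semialgebraic family.

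\begin{lemma}\label{l:limit}
The set $\Omega$ is semialgebraic.
\end{lemma}

\begin{proof}
Map $\R^d\cup\{\infty\}$ onto the unit sphere of $\R^{d+1}$ by stereographic
projection, and apply Lemma \ref{l:haus} to the images of $K_n\cup\{\infty\}$.
\end{proof}

The main point is that the exterior condition survives in the limit, even on parts
of $K$ that have no volume.

\begin{lemma}\label{l:closed}
If $u_n\in\F_{\Omega_n}$ and $u_n\to u$ weakly in $H^{\alpha/2}(\R^d)$, then
$u\in\F_\Omega$.
\end{lemma}

\begin{proof}
We may assume that $u_n\in C_c^\infty(\Omega_n)$. By Rellich's theorem, $u_n\to u$ in
$L^2_{\rm loc}$. We take $u$ quasi-continuous and show that $u=0$ q.e.\ on $K$.

(i) \emph{The interior of $K$.} Fix a ball $B$. The functions $\delta_{\Omega_n}$ are
$1$-Lipschitz when finite, so $\eta_n:=\sup_{K\cap B}\delta_{\Omega_n}\to0$. Every
point of $(K\cap B)\setminus K_n$ is within distance $\eta_n$ of $\partial K_n$. By
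Lemma \ref{l:tube}, $|(K\cap B)\setminus K_n|\to0$. Hence $u=0$ a.e.\ on $K$, and so
q.e.\ on the interior of $K$ \cite[Lemma 2.1.4]{FOT}.

By Lemma \ref{l:limit}, $\partial K$ is a finite union of smooth submanifolds of
dimension at most $d-1$. If $\alpha\le1$, all of them have zero capacity, and the
proof is complete. If $\alpha>1$, only those of dimension $d-1$ remain.

(ii) \emph{An estimate near a hypersurface.} Let $\alpha>1$. After a rotation, it
suffices to consider a graph $\{(y',g(y')):y'\in U\}\subset K$, where $U$ is an open
cube in $\R^{d-1}$ and $g$ is Lipschitz on $\R^{d-1}$. For $\eta\in(0,1)$, put
$S_\eta=\{(y',s):y'\in U,\ |s-g(y')|<\eta\}$. We claim that
\begin{equation}\label{e:strip}
\int_{S_\eta}u^2\,dy\le c_1\eta^\alpha ,
\end{equation}
with $c_1$ independent of $\eta$.

Divide $U$ into finitely many cubes $U_i$ on which $g$ oscillates by less than
$\eta$. Let $g_i$ be a value of $g$ on $U_i$, and set
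\[
A_{n,i}:=\{y'\in\R^{d-1}:\ (y',s)\in K_n\text{ for some }s\text{ with }|s-g_i|\le2\eta\}.
\]
For each $i$, these sets belong to a semialgebraic family. Take $B$ in (i) so that it
contains the graph over $U$. Once $\eta_n<\eta$, each point of $U_i$ is within distance
$\eta_n$ of $A_{n,i}$. Lemma \ref{l:tube}, applied in $\R^{d-1}$, gives
$|U_i\setminus A_{n,i}|\to0$. Thus $A_n:=\bigcup_i(U_i\cap A_{n,i})$ satisfies
$|U\setminus A_n|\to0$. (If $d=1$, then $U$ is a point and $A_n=U$ for large $n$.)

For $y'\in A_n$, the function $u_n(y',\cdot)$ has a zero within distance $3\eta$ of
$g(y')$. The embedding $H^{\alpha/2}(\R)\subset C^{(\alpha-1)/2}(\R)$ therefore gives
\[
u_n(y',s)^2\le c_2\eta^{\alpha-1}\|u_n(y',\cdot)\|^2_{H^{\alpha/2}(\R)},
\qquad y'\in A_n,\ |s-g(y')|<\eta .
\]
Integrating in $s$ and $y'$, we get
$\int_{S_\eta\cap(A_n\times\R)}u_n^2\,dy\le c_3\eta^\alpha\|u_n\|^2_{H^{\alpha/2}(\R^d)}$.
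Letting $n\to\infty$ proves \eqref{e:strip}.

(iii) \emph{Vanishing on the hypersurface.} Let $\zeta\in C_c^\infty(U\times\R)$ and
$w=\zeta u$. Choose a smooth $\psi:\R\to[0,1]$ that vanishes near $0$ and equals $1$
outside $(-1,1)$. Put $\psi_\eta(y',s)=\psi((s-g(y'))/\eta)$. Its Lipschitz constant is
at most $c_4/\eta$, and
\begin{equation}\label{e:cut}
\E(\psi_\eta w)\le2\E(w)+c_5\eta^{-\alpha}\int_{S_\eta}w^2\,dy .
\end{equation}
For $\alpha=2$ this is the product rule. For $\alpha<2$, we use that $\E(w)$ is a
constant multiple of $\iint(w(x)-w(y))^2|x-y|^{-d-\alpha}\,dx\,dy$, together with
\[
|(\psi_\eta w)(x)-(\psi_\eta w)(y)|\le|w(x)-w(y)|+|w(x)|\,|\psi_\eta(x)-\psi_\eta(y)|.
\]
If $\psi_\eta(x)\ne\psi_\eta(y)$, we may assume by symmetry that $\psi_\eta(x)<1$, and
then $x\in S_\eta$ or $w(x)=0$. Since
$\int(\psi_\eta(x)-\psi_\eta(y))^2|x-y|^{-d-\alpha}\,dy\le c_6\eta^{-\alpha}$, we obtain
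\eqref{e:cut}.

By \eqref{e:strip} and \eqref{e:cut}, the functions $\psi_\eta w$ are bounded in
$H^{\alpha/2}(\R^d)$. They converge to $w$ in $L^2$ as $\eta\to0$, and hence weakly in
$H^{\alpha/2}(\R^d)$. Each of them vanishes near the graph $\Sigma$ of $g$, so it lies in
the closed subspace $\F_{\Sigma^c}$. Therefore $w=0$ q.e.\ on $\Sigma$. As $\zeta$ is
arbitrary, $u=0$ q.e.\ on the graph over $U$.
\end{proof}

\begin{proposition}\label{p:cont}
For every ball $B$, the function
\[
F_B(\sigma):=\frac1{|B|}\int_Bp_\sigma(1,y,y)\,dy
\]
is bounded and continuous on $\X$.
\end{proposition}

\begin{proof}
Clearly $F_B\le p(1,0,0)$. By a diagonal argument, it is enough to prove that
$F_B(\sigma_n)\to F_B(\sigma)$ for sequences as above.

Let $R_n=(1+H_{\sigma_n})^{-1}$ and $R=(1+H_\sigma)^{-1}$, extended by zero to
$L^2(\R^d)$. Fix $f\in L^2(\R^d)$ and put $u_n=R_nf$. Then
$\E(u_n)+\int(1+|q_n|^\kappa)u_n^2\,dx\le\|f\|_2^2$. Let $u$ be a weak limit point of
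$(u_n)$ in $H^{\alpha/2}(\R^d)$. By Lemma \ref{l:closed} and Fatou's lemma, $u$ is in the
form domain of $H_\sigma$. Any $\varphi\in C_c^\infty(\Omega)$ belongs to
$C_c^\infty(\Omega_n)$ for large $n$. Testing the equation for $u_n$ with $\varphi$ and
passing to the limit, we find $u=Rf$. So $u_n\to Rf$ in $L^2_{\rm loc}$. Since
$|u_n|\le(1+(-\Delta)^{\alpha/2})^{-1}|f|\in L^2$, the convergence holds in $L^2(\R^d)$.

We have $e^{-H_{\sigma_n}/2}=h(R_n)$, where $h(s)=e^{(1-1/s)/2}$ and $h(0)=0$. As $h$ is
continuous on $[0,1]$, these operators converge strongly to $e^{-H_\sigma/2}$. Hence the
kernels $k_n:=p_{\sigma_n}(1/2,\cdot,\cdot)$ converge to
$k_\infty:=p_\sigma(1/2,\cdot,\cdot)$ as distributions.

By the spectral theorem, the functions
$k_n(y,\cdot)=e^{-H_{\sigma_n}/4}p_{\sigma_n}(1/4,y,\cdot)$ are bounded in
$H^{\alpha/2}(\R^d)$, uniformly in $n$ and $y$. Thus
$\|k_n(y,\cdot+z)-k_n(y,\cdot)\|_2\le c_1|z|^{\alpha/2}$. By symmetry and the
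Kolmogorov--Riesz theorem, $(k_n)$ is precompact in $L^2_{\rm loc}(\R^{2d})$. Moreover
$k_n\le p(1/2,\cdot,\cdot)\in L^2(B\times\R^d)$. So $k_n\to k_\infty$ in
$L^2(B\times\R^d)$. This proves the claim, because
$|B|F_B(\sigma_n)=\int_B\int_{\R^d}k_n^2$.
\end{proof}

In particular, $\sigma\mapsto p_\sigma(1,0,0)$ is Borel on $\X$. Indeed, it equals
$\lim_{s\to0}F_{B(0,s)}(\sigma)$ if $0\in\Omega$, and it vanishes otherwise.

\section{Step II: the limit measure}

\subsection{Convergence}

\begin{lemma}\label{l:bdd}
For all $R,\eta>0$, we have $\limsup_{r\to0}\mu_r(\Y_{R,\eta})<\infty$.
\end{lemma}

\begin{proof}
If $T_{x,r}\sigma_0\in\Y_{R,\eta}$, then $\rho(x')\ge\eta r$ for some $x'$ with
$|x'-x|\le Rr$. So $B(x,(R+\eta)r)$ contains a ball of radius $\eta r/2$ on which
$\rho>\eta r/2$. By Fubini's theorem, the set of such $x$ has measure at most
$(2+2R/\eta)^dv(\eta r/2)$. Now use \eqref{e:v}.
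\end{proof}

\begin{proposition}\label{p:mu}
As $r\to0$, $\mu_r$ converges vaguely to a Radon measure $\mu$ on $\Y$, which is
carried by $\X$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of $\phi\in C_c(\Y)$ for which
$(x,r,q)\mapsto\phi(r^{-1}(D-x),q)$ is semialgebraic. It is an algebra, and it is closed
under taking positive parts. It contains the functions
\[
(\Omega,q)\mapsto\big(\min\{\delta_\Omega(y),b\}-a\big)_+\big(c-\|q-q_0\|\big)_+,
\qquad0<a<b,\ c>0,
\]
where $y$ and $q_0$ are arbitrary and $\|\cdot\|$ is the Euclidean norm of the
coefficients. These functions separate the points of $\Y$ and have no common zero. By
the Stone--Weierstrass theorem, $\mathcal A$ is dense in $C_0(\Y)$.

Let $0\le\phi\in\mathcal A$. Then $v(r)\int\phi\,d\mu_r$ is the volume, at $s=r^\beta$,
of the set
\[
\big\{(x,w)\in\R^{d+1}:\ 0<w<\phi\big(r^{-1}(D-x),\,sP(x+r\,\cdot)\big)\big\}.
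\]
These sets form a semialgebraic family. By Lemma \ref{l:bdd}, $\int\phi\,d\mu_r$ is
bounded for small $r$. By Lemma \ref{l:vol} and \eqref{e:v}, it either vanishes for
small $r$, or is asymptotic to $cr^a\log^j(1/r)$ with $a\in\R$ and $j\in\mathbb Z$. A
bounded function of this form has a limit. Hence $\int\phi\,d\mu_r$ converges for every
$\phi\in\mathcal A$.

Now let $\phi\in C_c(\Y)$. Choose $0\le\chi\in\mathcal A$ that is positive on the support
of $\phi$. Given $\varepsilon>0$, approximate $\phi/\chi$ uniformly to obtain
$\psi\in\mathcal A$ with $|\phi-\chi\psi|\le\varepsilon\chi$. Since $\int\chi\,d\mu_r$
stays bounded, $\int\phi\,d\mu_r$ converges. The Riesz representation theorem gives
$\mu$. All $\mu_r$ are carried by the closed set $\X$, and so is $\mu$.
\end{proof}

\begin{lemma}\label{l:inv}
For all $y\in\R^d$ and $s>0$,
\begin{equation}\label{e:inv}
(T_{y,s})_*\mu=s^{d-\gamma}\mu,\qquad\mu(\{\sigma:\rho_\sigma(0)>s\})=s^{d-\gamma}.
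\end{equation}
Consequently,
\begin{equation}\label{e:At}
\int p_\sigma(t,0,0)\,\mu(d\sigma)=At^{-\gamma/\alpha},\qquad t>0 .
\end{equation}
If $\gamma=d$, then $\mu$ is the unit mass at $(\R^d,0)$.
\end{lemma}

\begin{proof}
By \eqref{e:mur} and \eqref{e:scale},
\[
(T_{y,s})_*\mu_r=\frac{v(rs)}{v(r)}\,\mu_{rs},\qquad
\mu_r(\{\rho_\sigma(0)>s\})=\frac{v(rs)}{v(r)},
\]
and this ratio tends to $s^{d-\gamma}$. The first identity in \eqref{e:inv} follows. The
set $\{\rho_\sigma(0)>s\}$ is open, and $\{\rho_\sigma(0)\ge s\}$ is compact. So the
second identity follows from vague convergence and the continuity of $s^{d-\gamma}$. For
\eqref{e:At}, integrate $p_\sigma(s^\alpha,0,0)=s^{-d}p_{T_{0,s}\sigma}(1,0,0)$.

Let $\gamma=d$. Then the set $\{\rho_\sigma(0)=\infty\}=\{(\R^d,0)\}$ has mass one, and
$\{0<\rho_\sigma(0)<\infty\}$ has mass zero. Every pair other than $(\R^d,0)$ satisfies
$0<\rho_\sigma(y)<\infty$ for some $y\in\Q^d$. By translation invariance, these pairs form
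a null set.
\end{proof}

\subsection{Decomposition into cylinders}

\begin{proposition}\label{p:nu}
There is a measure $\nu$ on pairs with semialgebraic $\Omega$ that satisfies
\eqref{e:nu}. For $\nu$-a.e.\ $\sigma$, every $H_\sigma(\xi)$ has discrete spectrum.
\end{proposition}

\begin{proof}
Let $\mathcal S_j$ be the set of pairs for which $\Omega$ can be described by $j$
polynomials of degree at most $j$, and let $\mathcal S_0=\emptyset$. The sets
$\mathcal S_j\setminus\mathcal S_{j-1}$ are translation invariant, and they cover $\X$ by
Lemma \ref{l:limit}. Each is parametrized as $\{\sigma_a\}$ by a semialgebraic set of
parameters $a$. The relation ``$\sigma_{a'}=T_{y,1}\sigma_a$ for some $y$'' is a
semialgebraic equivalence relation. Choose a semialgebraic set of representatives for each
$j$, and let $\mathcal T$ be their disjoint union.

Write $E_a=E_{\sigma_a}$, and let $\Pi_a$ be the orthogonal projection onto $E_a^\perp$.
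The map
\[
(a,y)\mapsto T_{y,1}\sigma_a,\qquad a\in\mathcal T,\ y\in E_a^\perp,
\]
is injective, and its image contains $\X$. It is Borel, because the distance functions
that define the topology of $\Y$ depend semialgebraically on $(a,y)$. By the
Lusin--Souslin theorem, it is a Borel isomorphism onto its image. We may thus regard $\mu$
as a $\sigma$-finite measure in the variables $(a,y)$. By \eqref{e:inv}, it is invariant
under $(a,y)\mapsto(a,y+\Pi_az)$ for each $z\in\R^d$.

The function $g(z)=e^{-\pi|z|^2}$ has integral one over every linear subspace. Let $\nu$
be the image of $g(y)\,\mu(da,dy)$ under $(a,y)\mapsto a$. For Borel $f\ge0$, Tonelli's
theorem and the invariance give
\begin{align*}
\int\!\int_{E_a^\perp}f(a,w)\,dw\,\nu(da)
&=\int_{\R^d}\!\int g(y)\,g(z-\Pi_az)\,f(a,y+\Pi_az)\,\mu(da,dy)\,dz\\
&=\int_{\R^d}\!\int g(y-\Pi_az)\,g(z-\Pi_az)\,f(a,y)\,\mu(da,dy)\,dz=\int f\,d\mu .
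\end{align*}
Identifying $a$ with $\sigma_a$, we obtain \eqref{e:nu}.

Apply \eqref{e:nu} to the indicator of $\{\rho_\sigma(0)>s\}$. By \eqref{e:inv}, for
$\nu$-a.e.\ $\sigma$ the set $\{y\in E_\sigma^\perp:\rho_\sigma(y)>s\}$ has finite measure
in $E_\sigma^\perp$ for every rational $s>0$, and hence for every $s>0$. The restriction of
$\rho_\sigma$ to $E_\sigma^\perp$ is the local radius of the cross-section. Theorem
\ref{Main}(1), applied in $E_\sigma^\perp$, shows that $H_\sigma(0)$ has discrete spectrum.
(This is trivial if $E_\sigma^\perp=\{0\}$.) Finally, $H_\sigma(\xi)\ge H_\sigma(0)$.
\end{proof}

\section{Step III: the heat trace}

Let $F:=F_{B(0,1)}$. By \eqref{e:scale}, Fubini's theorem and the translation invariance
of $\mu$,
\begin{equation}\label{e:ZF}
\frac{r^dZ(r^\alpha)}{v(r)}=\int F\,d\mu_r,\qquad A=\int F\,d\mu .
\end{equation}
By Proposition \ref{p:cont} and Tietze's theorem, $F|_\X$ has a continuous extension to
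$\Y$. Hence
\begin{equation}\label{e:chi}
\lim_{r\to0}\int\chi F\,d\mu_r=\int\chi F\,d\mu,\qquad\chi\in C_c(\Y).
\end{equation}

\begin{lemma}\label{l:Zlow}{\bf(Lower bound)}
We have $\liminf_{r\to0}\int F\,d\mu_r\ge A$. In particular, $A<\infty$.
\end{lemma}

\begin{proof}
Let $\chi$ increase to $1$ in \eqref{e:chi}. The finiteness of $A$ follows from
\eqref{e:order} and \eqref{e:ZF}.
\end{proof}

\begin{lemma}\label{l:Zup}{\bf(Upper bound)}
We have $\limsup_{r\to0}\int F\,d\mu_r\le A$. In particular, $A>0$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,d^{-1/2})$, let $t=r^\alpha$, and let $U$ be the union of the narrow cubes
of side $\eta r$. Suppose that $T_{x,r}\sigma_0\notin\Y_{2,\theta\eta}$. Then
$\rho<\theta\eta r$ on $B(x,2r)$. A cube of side $\eta r$ that meets $B(x,r)$ lies in
$B(x,2r)$, so it is narrow by Lemma \ref{l:cube}(i). Thus $B(x,r)\subset U$. By
\eqref{e:scale} and Fubini's theorem,
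\[
\int_{\Y\setminus\Y_{2,\theta\eta}}F\,d\mu_r\le\frac{r^d}{v(r)}\int_Up_{\sigma_0}(t,z,z)\,dz .
\]
Let $(\varphi_n)$ be an orthonormal basis of eigenfunctions of $H$, with eigenvalues
$\lambda_n$. Lemma \ref{l:cube}(ii) gives $\int_U\varphi_n^2\le c_1\eta^\alpha t\lambda_n$.
Therefore
\[
\int_Up_{\sigma_0}(t,z,z)\,dz=\sum_ne^{-t\lambda_n}\int_U\varphi_n^2\,dz
\le c_1\eta^\alpha\sum_nt\lambda_ne^{-t\lambda_n}\le c_1\eta^\alpha Z(t/2).
\]
By \eqref{e:order} and \eqref{e:v}, $Z(t/2)\le c_2r^{-d}v(r)$ for small $r$. The constants
do not depend on $\eta$.

Take $\chi\in C_c(\Y)$ with $0\le\chi\le1$ and $\chi=1$ on $\Y_{2,\theta\eta}$. Then
\eqref{e:chi} yields $\limsup_{r\to0}\int F\,d\mu_r\le A+c_1c_2\eta^\alpha$. Let
$\eta\to0$. The positivity of $A$ follows from \eqref{e:order} and \eqref{e:ZF}.
\end{proof}

\begin{proposition}\label{p:final}
The relations \eqref{e:main} and \eqref{e:cyl} hold.
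\end{proposition}

\begin{proof}
The two lemmas and \eqref{e:ZF} give the asymptotics of $Z(t)$. Since
$t^{-d/\alpha}v(t^{1/\alpha})$ is regularly varying at zero with index $-\gamma/\alpha$,
Karamata's Tauberian theorem gives those of $N(\lambda)$.

Let $\sigma$ be a pair with semialgebraic $\Omega$. The kernel of $e^{-tH_\sigma(\xi)/2}$
is the Fourier transform of $p_\sigma(t/2,\cdot,\cdot)$ along $E_\sigma$. By Plancherel's
theorem,
\begin{equation}\label{e:plan}
\int_{E_\sigma^\perp}p_\sigma(t,y,y)\,dy
=\int_{E_\sigma^\perp}\!\int_{\R^d}p_\sigma(t/2,y,z)^2\,dz\,dy
=\int_{E_\sigma}\Tr e^{-tH_\sigma(\xi)}\,\frac{d\xi}{(2\pi)^{\dim E_\sigma}} .
\end{equation}
Integrate against $\nu$, and use \eqref{e:nu} and \eqref{e:At}. We find that the
non-decreasing function
\[
\lambda\mapsto\int\!\int_{E_\sigma}N\big(\lambda;H_\sigma(\xi)\big)\,
\frac{d\xi}{(2\pi)^{\dim E_\sigma}}\,\nu(d\sigma)
\]
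has Laplace--Stieltjes transform $At^{-\gamma/\alpha}$. By uniqueness, it equals
$C_\alpha\lambda^{\gamma/\alpha}$. Taking $\lambda=1$ gives \eqref{e:cyl}.
\end{proof}

\section{Further remarks on Theorem \ref{Main}}

Part (1) of Theorem \ref{Main} and \eqref{e:v} are contained in Proposition
\ref{p:order}. The convergence of $\mu_r$ is Proposition \ref{p:mu}, and $0<A<\infty$ by
Lemmas \ref{l:Zlow} and \ref{l:Zup}. Propositions \ref{p:nu} and \ref{p:final} give
\eqref{e:main} and part (2)(ii). If $\gamma=d$, then Lemma \ref{l:inv} gives
$A=p(1,0,0)=(2\pi)^{-d}|B(0,1)|\,\Gamma(1+d/\alpha)$, which is part (2)(i). This completes
the proof.

The next example extends the two logarithmic laws quoted in Section 1 to every order
$\alpha$.

\begin{example}
(i) If $d\ge2$, $D=\{|x_1\cdots x_d|<1\}$ and $V=0$, then
\[
N(\lambda)\sim\frac{|B(0,1)|}{\pi^d(d-1)!}\Big(\frac d\alpha\Big)^{d-1}
\lambda^{d/\alpha}\log^{d-1}\lambda .
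\]
(ii) If $D=\R^2$ and $V=|x_1x_2|^\kappa$, then
\[
N(\lambda)\sim\frac{\Gamma(1+2/\alpha)\,\Gamma(1+1/\kappa)}{\pi\,\Gamma(2/\alpha+1/\kappa)}\,
\lambda^{2/\alpha+1/\kappa}\log\lambda .
\]
\end{example}

\begin{proof}
(i) Let $W_s=\{x:\prod_i(|x_i|+s)<1\}$. Then
$W_r\subset\{\delta_D>r\}\subset W_{r/\sqrt d}$. The substitution $|x_i|+s=se^{u_i}$ shows
that $|W_s|\sim2^d(d\log(1/s))^{d-1}/(d-1)!$ as $s\to0$. So $\gamma=d$, and Theorem
\ref{Main}(2)(i) applies.

(ii) The magnified polynomial is $q(y)=r^\beta(x_1+ry_1)(x_2+ry_2)$. By symmetry, consider
the sector $x_1>|x_2|$. In the coordinates $x_1$ and $c=r^\beta x_1x_2$, we have
$dx=r^{-\beta}\,dc\,dx_1/x_1$. If the coefficients of $q$ are bounded by $M$, then $|c|\le M$
and
\[
|c|^{1/2}r^{-\beta/2}<x_1\le Mr^{-1-\beta}.
\]
For $c\ne0$, this interval has logarithmic length $(1+\beta/2+o(1))\log(1/r)$. Where
$x_1\le r^{-1-\beta}/\log(1/r)$, the polynomial $q-c$ tends to zero uniformly. The rest of the
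interval has logarithmic length $O(\log\log(1/r))$. Adding the four sectors, we get for
$\phi\in C_c(\Y)$
\[
\lim_{r\to0}\frac{r^\beta}{\log(1/r)}\int\phi(T_{x,r}\sigma_0)\,dx
=2(2+\beta)\int_\R\phi(\R^2,c)\,dc .
\]
Together with the normalization in \eqref{e:inv}, this shows that $\gamma=2+\beta$, $k=1$,
$c_0=4\gamma$, and $\mu$ is the measure $dc/2$ on constant polynomials. Hence
$A=(4\pi)^{-1}\Gamma(1+2/\alpha)\Gamma(1+1/\kappa)$, and \eqref{e:main} gives the claim.
\end{proof}

\begin{remark}
(i) The threshold $\alpha=1$ in the proof of Lemma \ref{l:closed} is visible in the constant.
Let $V=0$ and $D=\{x_1>1,\ x_1^{-1}<|x_2|<x_1^{-1/2}\}$. The argument of Example
\ref{ex:horn} applies, with $b=1/2$ and $\omega=(-1,1)\setminus\{0\}$. For $\alpha\le1$, a
point has zero capacity in $\R$. So this union of two disjoint horns has the same leading
asymptotics as the single horn $\{x_1>1,\ |x_2|<x_1^{-1/2}\}$. For $\alpha>1$, the wall between
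them leaves a Dirichlet condition at $0$ in the cross-section.

\noindent(ii) The argument gives no remainder estimate, because Propositions \ref{p:cont} and
\ref{p:mu} rest on compactness and approximation. It also does not cover sets outside the
semialgebraic class, such as horns that narrow logarithmically.
\end{remark}

\end{document}
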